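\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}

\title{Resonance between invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p,q\ge 2$ be integers with $\log q/\log p$ irrational, and let
$\mu$ be a measure on the circle which is invariant, ergodic and of
positive entropy under multiplication by $p$. We prove that the image
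of $\mu$ under multiplication by $q^n$ converges to Lebesgue measure,
with no averaging and no exceptional values of $n$. This is the
positive entropy case of a conjecture of Furstenberg, which is known
to fail in zero entropy. More generally, for an ergodic measure of
positive entropy of a totally irreducible toral endomorphism, every
frequency with a large Fourier coefficient is a sum of boundedly many
vectors taken from finitely many rational orbits. It follows that the
convolution of two such measures has Fourier decay unless the two maps
are algebraically resonant. We also deduce the conjectures of Lagarias
that the real and $3$-adic exceptional sets for ternary expansions of
powers of $2$ have dimension zero.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Objects built from two unrelated scalings are expected to share no
structure. Results in this direction usually come from an average,
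over a parameter or over time, and so they leave room for exceptions.
Peres and Shmerkin \cite{peres-shmerkin} removed the exceptional
parameters for sums of self-similar sets: a loss of dimension can only
be caused by an algebraic relation between the contraction ratios.
Dimension, however, is itself an average over scales, and does not
detect a resonance confined to a thin set of frequencies. In this paper
we rule out such resonances, for all ergodic measures of positive
entropy.

Let $\TT=\RR/\ZZ$ and $T_p(x)=px \bmod 1$. All measures are Borel
probability measures, and ergodic measures are understood to be
invariant. Our first result is:

\begin{theorem} \label{th:circle}
Let $p,q\ge 2$ be integers with $\log q/\log p$ irrational. If $\mu$
is ergodic and has positive entropy for $T_p$, then $T_q^n\mu$
converges weakly to Lebesgue measure as $n\to\infty$.
\end{theorem}

This is deduced from a description of all the large Fourier
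coefficients of $\mu$, in which $q$ plays no role and which holds in
every dimension. A nonsingular $d\times d$ integer matrix $A$ is
\textbf{totally irreducible} if the characteristic polynomial of $A^k$
is irreducible over $\QQ$ for every $k\ge 1$. We do not assume that
$A$ is hyperbolic, nor that it is invertible on $\TT^d$; for $d=1$ the
maps $T_p$ are examples. Points are column vectors and frequencies are
row vectors. We write $e(s)=\exp(2\pi i s)$ and
$\widehat{\mu}(\chi)=\int e(\chi x)\,d\mu(x)$ for $\chi\in\ZZ^d$.

Call a subset of $\QQ^d$ \textbf{$A$-sparse} if, for some finite
$F\subset\QQ^d$ and some $r$, it is contained in
\[
\Sigma(F,r)=\left\{\psi_1A^{j_1}+\cdots+\psi_lA^{j_l}:\ 0\le l\le r,\
\psi_i\in F,\ j_i\in\ZZ\right\}.
\]
When $d=1$ and $A=p$, a set of integers is sparse if, after
multiplication by a fixed positive integer, its elements are sums of
boundedly many terms $\pm p^j$. The main theorem is the following.

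\begin{theorem} \label{th:sparse}
Let $A$ be totally irreducible, and let $\mu$ be a measure on $\TT^d$
which is ergodic and has positive entropy for $A$. Then for every
$\e>0$ the set
\[
\{\chi\in\ZZ^d: |\widehat{\mu}(\chi)|\ge\e\}
\]
is $A$-sparse.
\end{theorem}

On the circle this is sharp: every sparse set of integers is contained
in such a set for some $\mu$ and $\e$. See Section \ref{sec:remarks}.

In analogy with \cite{peres-shmerkin}, we introduce two kinds of
resonance. Two measures $\mu,\nu$ on $\TT^d$ are \textbf{spectrally
resonant} if $\widehat{\mu*\nu}(\chi)$ does not tend to $0$ as
$|\chi|\to\infty$. Two matrices $A,B$ are \textbf{algebraically
resonant} if $\alpha^i=\beta^j$ for some eigenvalues $\alpha$ of $A$
and $\beta$ of $B$, and some nonzero integers $i,j$.

\begin{theorem} \label{th:resonance}
Let $A,B$ be totally irreducible $d\times d$ matrices, not necessarily
commuting. Let $\mu$ and $\nu$ be ergodic measures of positive entropy
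for $A$ and $B$ respectively. If $\mu,\nu$ are spectrally resonant,
then $A,B$ are algebraically resonant.
\end{theorem}

For example, let $X,Y\subsetneq\TT$ be closed sets of positive
dimension, invariant under $T_p$ and $T_q$ respectively, with $\log
q/\log p$ irrational. Neither set carries a measure whose Fourier
coefficients tend to zero. By Theorem \ref{th:resonance} their sum
$X+Y$ always does, however small the two dimensions are.

The rest of this section reviews earlier work and states two more
applications. Section \ref{sec:criterion} contains the Diophantine
part of the argument. Theorem \ref{th:sparse} is proved in Section
\ref{sec:main}, and all the other theorems are derived from it in
Section \ref{sec:remaining}. Section \ref{sec:remarks} discusses
sharpness and lists some problems.

\subsection{Background}

Throughout this discussion $\log q/\log p$ is irrational. Furstenberg
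\cite{furstenberg} proved that no infinite proper closed subset of
$\TT$ is invariant under both $T_p$ and $T_q$. He later proposed
several stronger forms of this independence, which involve objects
invariant under just one of the two maps.

One group of conjectures concerns dimension. The formula
$\dim(X+Y)=\min(\dim X+\dim Y,1)$ was obtained in
\cite{peres-shmerkin} for non-resonant self-similar sets, and by
Hochman and Shmerkin \cite{hochman-shmerkin1} for invariant sets and
measures. Shmerkin \cite{shmerkin} and Wu \cite{wu} proved the
corresponding bound for intersections. Nazarov, Peres and Shmerkin
\cite{nps} showed that individual frequencies matter even when the
dimension is as expected. For a residual set of dilations of one
factor, the convolution of the Cantor measures with ratios $1/3$ and
$1/4$ has dimension $1$ but no Fourier decay, and is therefore
singular.

A second group concerns equidistribution. Lyons \cite{lyons} records
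the conjecture that $T_q^n\mu$ converges to Lebesgue measure for every
non-atomic $T_p$-invariant $\mu$. This would imply that Lebesgue
measure is the only non-atomic measure invariant under both maps. For
jointly ergodic measures of positive entropy the latter statement is
the theorem of Rudolph \cite{rudolph} and Johnson \cite{johnson}.

The result closest to ours is due to Johnson and Rudolph
\cite{johnson-rudolph}: under the hypotheses of Theorem
\ref{th:circle}, convergence holds along a set of $n$ of density one.
Host \cite{host1} proved for coprime $p,q$ that $\mu$-almost every
point is normal in base $q$; see \cite{hochman-shmerkin2} and
\cite{hochman-host} for the general case. In the other direction,
Badea and Grivaux \cite{badea-grivaux} disproved the conjecture as
stated: it fails for a Baire generic invariant measure. Such measures
have zero entropy. (For what can be said in zero entropy, see
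\cite{hochman-dense}.) As far as we know, it was open whether
exceptional $n$ can occur in positive entropy.

When the digits are independent, $\widehat{\mu}$ is an explicit
infinite product, and results like Theorems \ref{th:circle} and
\ref{th:resonance} go back to Senge and Straus \cite{senge-straus}.
For a general ergodic measure there is neither a product formula nor a
rate of mixing.

On higher dimensional tori, measures of positive entropy invariant
under commuting maps were studied by Katok and Spatzier
\cite{katok-spatzier} and by Einsiedler and Lindenstrauss
\cite{einsiedler-lindenstrauss}. Averaged equidistribution results for
measures invariant under a single map appear in \cite{meiri-peres} and
\cite{host2}.

\subsection{Further results}

Theorem \ref{th:circle} is a special case of the next result, which
also gives mixing of all orders.

\begin{theorem} \label{th:torus}
Let $A$ and $\mu$ be as in Theorem \ref{th:sparse}. Let $B$ be a
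nonsingular integer matrix commuting with $A$, such that $B^i\neq A^j$
for all $i\ge1$ and $j\in\ZZ$. Then $B^n\mu$ converges weakly to the
Haar measure $\mathbf{m}$ of $\TT^d$. Moreover, if $x$ has law $\mu$,
then for each $k$ the law of
\[
(x,B^{n_1}x,\ldots,B^{n_k}x)
\]
converges to $\mu\times\mathbf{m}^k$ as $n_1,\,n_2-n_1,\ldots,\,
n_k-n_{k-1}\to\infty$.
\end{theorem}

By dominated convergence, ergodicity can be replaced by the assumption
that almost every ergodic component has positive entropy. If such a
measure is also $B$-invariant, it must be $\mathbf{m}$. Thus we
recover the Rudolph--Johnson theorem and its analogue for a totally
irreducible matrix; neither is used in our proof.

Erd\H{o}s conjectured that the ternary expansion of $2^n$ contains the
digit $2$ for all $n>8$. Lagarias \cite{lagarias} placed this problem
in a dynamical setting by considering the sets
\begin{align*}
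\mathcal{E}(\RR_+)&=\{x>0: 2^nx \text{ has no ternary digit $2$, for
infinitely many } n\ge 0\},\\
\mathcal{E}(\ZZ_3)&=\{x\in\ZZ_3: 2^nx \text{ has no $3$-adic digit
$2$, for infinitely many } n\ge 0\}.
\end{align*}
He conjectured that both have Hausdorff dimension zero, and proved that
$\dim\mathcal{E}(\ZZ_3)\le 1/2$. Abram, Bolshakov and Lagarias
\cite{abl} lowered the bound to $\log_3\frac{1+\sqrt5}{2}\approx
0.438$. The theorems of Shmerkin and Wu do not apply directly, since
the sets to be intersected are rational multiples of a single Cantor
set.

\begin{theorem} \label{th:lagarias}
Let $p,q\ge2$ be integers with $\log q/\log p$ irrational. There is a
set $E\subset\TT$ of packing dimension zero such that, for every
$x\notin E$ and every infinite $\mathcal{N}\subset\NN$, the set
\[
\{p^mq^nx: m\in\NN,\ n\in\mathcal{N}\}
\]
is dense in $\TT$. The sets $\mathcal{E}(\RR_+)$ and
$\mathcal{E}(\ZZ_3)$ have packing dimension zero, and hence Hausdorff
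dimension zero.
\end{theorem}

\section{A rationality criterion} \label{sec:criterion}

In this section and the next, $A$ is totally irreducible and has an
eigenvalue $\alpha$ with $|\alpha|>1$; otherwise there are no measures
of positive entropy. We write $\|s\|$ for the distance from $s\in\RR$
to $\ZZ$, and $|\cdot|$ for Euclidean and operator norms.

By irreducibility, the eigenvalues of $A$ are simple, $\QQ[A]$ is a
field of degree $d$, and every nonzero rational row or column vector
is cyclic for $A$. Split $\RR^d=V^u\oplus V^c\oplus V^s$ according to
whether the eigenvalues have modulus greater than, equal to or less
than $1$, and write $y=y^u+y^c+y^s$. Note that $A$ preserves an inner
product on $V^c$. Let $W$ be the space of real row vectors that vanish
on $V^c\oplus V^s$. For a row vector $\chi$, define $\chi^u\in W$ by
$\chi^uy=\chi y^u$. Fix $\lambda>1$ such that $A^{-n}$ has norm
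$O(\lambda^{-n})$ on $V^u$ and on $W$.

Choose an eigenvector $v$ for $\alpha$ with entries in $\ZZ[\alpha]$.
Its Galois conjugates form a basis of $\mathbb{C}^d$. So if
$\chi\in\ZZ^d\setminus\{0\}$, then $\chi^uv=\chi v$ is a nonzero
algebraic integer whose conjugates are $O(|\chi|)$. Taking the norm we
get
\begin{equation} \label{eq:liouville}
|\chi^u|\ge c_A|\chi|^{1-d}\qquad(\chi\in\ZZ^d\setminus\{0\}),
\end{equation}
with $c_A>0$. We say that $t\in W$ is \textbf{rational} if $t=\psi^u$
for some $\psi\in\QQ^d$.

The next proposition rests on the observation that very good rational
approximations at consecutive scales must coincide. This device, due
in a related context to Solomyak and Shmerkin, is used in
\cite{hochman-overlaps} for projections of the one-dimensional
Sierpinski gasket.

\begin{prop} \label{prop:criterion}
There are integers $M,K\ge2$, depending only on $A$, with the
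following property. Let $t\in W$, and suppose that for every large $m$
there is $N\in\ZZ^d$ such that
\[
0<|N|\le(2|A|)^m\quad\text{and}\quad \|tA^iN\|\le 2/M\ \text{ for }
0\le i\le Km.
\]
Then $t$ is rational.
\end{prop}

\textit{Proof}. Below, $C$ denotes constants which depend only on $A$
(not on $K$), and $m$ is large in terms of $t$. Let $M$ exceed twice
the sum of the absolute values of the coefficients of the
characteristic polynomial of $A$. Let $k_i$ be the integer nearest to
$tA^iN$. The sequence $tA^iN$ satisfies the linear recurrence given by
this polynomial. So does $(k_i)_{0\le i\le Km}$, since the error in
the recurrence is an integer of absolute value less than $1$.

Let $D_m$ be the nonsingular integer matrix with columns
$N,AN,\ldots,A^{d-1}N$, and put
\[
\psi_m=(k_0,\ldots,k_{d-1})D_m^{-1}\in\QQ^d .
\]
By Cramer's rule, $|\det D_m|$, $|D_m^{-1}|$ and $|\psi_m|$ are at
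most $e^{Cm}$. The recurrence gives $\psi_mA^iN=k_i$ for all $i\le
Km$. Hence the entries of $(t-\psi_m)A^{Km-d}D_m$ are at most $1$ in
absolute value, and $|(t-\psi_m)A^{Km-d}|\le e^{Cm}$. Projecting to
$W$, we obtain
\begin{equation} \label{eq:approx}
|t-\psi_m^u|\le e^{Cm}\lambda^{-Km}.
\end{equation}
The integer vector $\chi=\det(D_mD_{m+1})(\psi_m-\psi_{m+1})$
therefore satisfies $|\chi|\le e^{Cm}$ and $|\chi^u|\le
e^{Cm}\lambda^{-Km}$. If $K$ is large enough, (\ref{eq:liouville})
forces $\chi=0$. Thus $\psi_m$ is eventually constant, and
(\ref{eq:approx}) shows that $t$ is rational. \qed

\medskip

The irreducibility of the higher powers of $A$ enters only through the
following lemma.

\begin{lemma} \label{lem:span}
Let $\delta>0$. If $R$ is large enough and $J\subset\{0,\ldots,R-1\}$
has at least $\delta R$ elements, then $\{A^j:j\in J\}$ spans $\QQ[A]$
over $\QQ$.
\end{lemma}

\textit{Proof}. By Szemer\'edi's theorem \cite{szemeredi}, $J$
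contains a progression $j,j+l,\ldots,j+(d-1)l$ with $l\ge1$. As $A^l$
has degree $d$ over $\QQ$, the corresponding powers of $A$ are
linearly independent. \qed

\section{Proof of Theorem \ref{th:sparse}} \label{sec:main}

We begin with an outline in the case of $T_p$. Given a sequence of
frequencies, write them as $t_np^{j_n}$ with $t_n$ of order $1$, and
assume that $t_n\to t$. Suppose that the Fourier coefficients stay
large. A martingale argument then shows that, for most $j$, a fixed
multiple of the phase $tp^jx \bmod 1$ can be predicted from the past
of $x$ (in the natural extension) and from the digits of $x$ near
position $j$. The digits in between are not needed. Positive entropy
allows us to change the first $m$ digits while keeping the past and a
much longer block of later digits. This changes $p^mx$ by nearly an
integer $N\neq0$ and does not change the predictions, so $tp^iN$ stays
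close to $\ZZ$ for a long time. By Proposition \ref{prop:criterion},
$t$ is rational.

When $t$ is rational, the frequency is the sum of a leading term
$tp^{j_n}$ and a much smaller remainder. The Fourier coefficient splits
accordingly into two factors, and we repeat the argument with the
remainder. Each leading term costs a definite factor, so there can be
only boundedly many of them.

The splitting of Fourier coefficients was used by Lyons \cite{lyons}
for measures with trivial tail; here it is done conditionally on the
tail. Fourier transforms of the conditional measures given the past
are also central to Hochman's proof of Host's theorem
\cite{hochman-host}, where they are averaged over $t$. The new point
is Proposition \ref{prop:rational}, which deals with each individual
$t$.

\bigskip

\noindent\textbf{Notation and coding}. In order to use rational
frequencies we pass to the solenoid
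\[
S=(\RR^d\times\widehat{\ZZ}^d)/\{(n,-n):n\in\ZZ^d\},
\]
where $\widehat{\ZZ}$ is the profinite completion of $\ZZ$. This is
the dual group of $\QQ^d$. Its characters are $e_\chi(y,z)=e(\chi
y+\chi z)$, where $\chi z\in\QQ/\ZZ$ is computed by reducing $z$
modulo a denominator of $\chi$. The matrix $A$ acts on $S$ as an
automorphism, $e_\chi\circ A=e_{\chi A}$, and $(y,z)\mapsto y \bmod
\ZZ^d$ is a factor map onto $\TT^d$. Fix an ergodic measure $\PP$ on
$S$ which projects to $\mu$. (Take a limit of averages of any lift of
$\mu$, and then a typical ergodic component.) Expectation, entropy $H$,
mutual information $I$ and the norm $\|\cdot\|_2$ refer to $\PP$.

Choose a translate $U$ of $[0,1)^d$ whose boundary projects to a
$\mu$-null set. For $x\in S$ and $j\in\ZZ$ there is a unique
representative $(y_j,z_j)\in U\times\widehat{\ZZ}^d$ of $A^jx$. The
\textbf{digits} $\omega_j=Ay_j-y_{j+1}$ take finitely many values in
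$\ZZ^d$, and
\begin{equation} \label{eq:recursion}
y_{j+1}=Ay_j-\omega_j,\qquad z_{j+1}=Az_j+\omega_j .
\end{equation}
Since the $y_j$ are bounded,
\begin{equation} \label{eq:series}
y_0^u=\sum_{j\ge0}A^{-j-1}\omega_j^u,\qquad
y_0^s=-\sum_{j\ge1}A^{j-1}\omega_{-j}^s .
\end{equation}
For $m\ge0$ put
\[
N_m=A^my_0-y_m=\sum_{0\le j<m}A^{m-1-j}\omega_j\in\ZZ^d.
\]

The \textbf{past} at time $n$ is the $\sigma$-algebra $\A_n$ generated
by $(\omega_j)_{j<n}$, $y_n^c$ and $z_n$. As $A$ is injective on $V^c$
and on $\widehat{\ZZ}^d$, (\ref{eq:recursion}) gives
$\A_{n+1}=\A_n\vee\sigma(\omega_n)$. By (\ref{eq:series}), $y_0^s$ is
$\A_0$-measurable. Hence, for every $\chi\in\QQ^d$,
\begin{equation} \label{eq:character}
e_\chi(x)=e(\chi^uy_0)\times(\text{an $\A_0$-measurable function of
modulus } 1).
\end{equation}
The tail $\T=\bigcap_n\A_n$ is invariant under $A$. Define
\[
\Phi(\chi)=\EE[e_\chi\,|\,\T]\qquad(\chi\in\QQ^d).
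\]
Then $\Phi(\chi A)=\Phi(\chi)\circ A$, and
$\widehat{\mu}(\chi)=\EE\,\Phi(\chi)$ for $\chi\in\ZZ^d$.

\bigskip

\noindent\textbf{Entropy of the past}. Let $h$ be the entropy of
$(S,\PP,A)$. It is positive because $\mu$ is a factor. For a finite
partition $\Q$ write $\Q_m^n=\bigvee_{m\le j<n}A^{-j}\Q$. The facts in
the next lemma are of a standard kind; we prove them in the form we
need.

\begin{lemma} \label{lem:entropy}
We have $H(\omega_0|\A_0)=h$. Furthermore:
\begin{enumerate}
\item[(i)] If a finite partition $\Q$ determines $\omega_0$, then
$I(\Q_0^n;\A_0)=o(n)$.
\item[(ii)] $H(N_m|\A_0)=mh-o(m)$.
\item[(iii)] Almost surely, the conditional law of $y_0$ given $\A_0$
has no atoms.
\end{enumerate}
\end{lemma}

\textit{Proof}. Let $\B=\sigma(\omega_j: j<0)$ and let
$h'=H(\omega_0|\B)\le h$ be the entropy of the digit process. Consider
a partition $\Q$ which records $z_0\bmod b$, for an integer $b\ge 1$,
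and the position of $y_0$ in a finite partition of $U$ into boxes with
null boundaries. Suppose we know $\omega_0,\ldots,\omega_{n+L}$, the
residue $z_0\bmod b$, and $y_0$ up to an error $\eta$. By
(\ref{eq:recursion}) and (\ref{eq:series}), for $0\le j<n$ we then
know $z_j\bmod b$, and $y_j$ up to $O(\eta+\lambda^{-L})$. So we can
guess the atom of $\Q$ containing $A^jx$ with a probability of error
which tends to $0$, uniformly in $j$ and $n$, as $\eta\to0$ and
$L\to\infty$. By Fano's inequality the entropy of $A$ with respect to
$\Q$ is at most $h'$. An increasing sequence of such partitions
generates the Borel sets, so $h=h'$.

Next, let $\gamma$ be a standard Gaussian vector in $V^c$ for an
$A$-invariant inner product, independent of $x$. For $\eta>0$ set
\[
\Xi_j=(y_j^c+\eta A^j\gamma,\ z_j\bmod b).
\]
The process $(\omega_j,\Xi_j)$ is stationary, $\Xi_j$ is a function of
$\Xi_0,\omega_0,\ldots,\omega_{j-1}$ for $j\ge 0$, and
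$I(x;\Xi_0)<\infty$. By the chain rule,
\[
nH(\omega_0|\B,\Xi_0)\ge H(\omega_0,\ldots,\omega_{n-1}|\B,\Xi_0)\ge
nh-I(x;\Xi_0).
\]
Letting $n\to\infty$ we see that $\omega_0$ and $\Xi_0$ are
conditionally independent given $\B$. Now let $\eta\to0$. Since $b$ is
arbitrary, $\omega_0$ and $(y_0^c,z_0)$ are conditionally independent
given $\B$. Thus $H(\omega_0|\A_0)=h$, and so
$H(\omega_0,\ldots,\omega_{n-1}|\A_0)=nh$.

Part (i) follows, since $H(\Q_0^n)\le nh+o(n)$ while
$H(\Q_0^n|\A_0)\ge nh$.

For (ii), note that $\A_0$ and $N_m$ determine $A^jy_0=N_j+y_j$ up to
$O(\lambda^{j-m})$, for $0\le j\le m$. They therefore determine $N_j$
unless $y_j$ is this close to $\partial U$. So
$\omega_j=N_{j+1}-AN_j$ can be guessed with a probability of error
which tends to $0$ as $m-j\to\infty$. Fano's inequality gives
$H(\omega_0,\ldots,\omega_{m-1}|\A_0,N_m)=o(m)$, and (ii) follows.

Finally, the conditional information of
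$(\omega_0,\ldots,\omega_{n-1})$ given $\A_0$ is an ergodic sum of a
function with mean $h>0$, so it tends to infinity almost surely. Since
$y_0$ determines $(\omega_j)_{j\ge0}$, this gives (iii). \qed

\bigskip

\noindent\textbf{Irrational frequencies are forgotten}. For $t\in W$
and $n\ge0$ define
\[
c_n(t)=\big\|\EE[e(tA^ny_0)\,|\,\A_0]\big\|_2 .
\]
For each $n$ this is a continuous function of $t$.

\begin{prop} \label{prop:rational}
If $t\in W$ is not rational, then $c_n(t)\to0$ as $n\to\infty$.
\end{prop}

\textit{Proof}. Write $\zeta_j=tA^jy_0$, $G_j=\EE[e(\zeta_j)|\A_0]$
and $c_j=\|G_j\|_2$.

\smallskip

\textit{Step 1: a martingale identity}. Let $0\le a\le j$. We have
\[
\zeta_j=tA^aN_{j-a}+\zeta_a\circ A^{j-a},
\]
and $N_{j-a}$ is $\A_{j-a}$-measurable. Therefore
\[
\EE[e(\zeta_j)\,|\,\A_{j-a}]=e(\zeta_j)\cdot f_a\circ A^j,
\quad\text{where } f_a=\big(e(-\zeta_a)G_a\big)\circ A^{-a}.
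\]
This function has norm $c_a$, and its conditional expectation given
$\A_0$ is $G_j$. By orthogonality,
\begin{equation} \label{eq:martingale}
\big\|e(\zeta_j)\cdot f_a\circ A^j-G_j\big\|_2^2=c_a^2-c_j^2 .
\end{equation}
In particular $c_n$ decreases to a limit $c$. We assume that $c>0$ and
show that $t$ is rational.

Since $|G_j|=|f_j|\circ A^j$, (\ref{eq:martingale}) also shows that
$|f_a|$ converges in $L^2$ to a function $g\ge0$ with $\|g\|_2=c$. Let
\[
\Omega=\{g\ge c/2\},\qquad \delta=\PP(\Omega)/2>0.
\]

\smallskip

\textit{Step 2: prediction of the phases}. Let $M,K$ be as in
Proposition \ref{prop:criterion}. Choose $\e>0$ so small that any
random variable with $M$ possible values, one of which has probability
at least $1-2\e$, has entropy at most $h/(4K)$.

By the ergodic theorem we can choose $R$, as large as Lemma
\ref{lem:span} requires, such that the random set
\[
J_j=\{0\le i<R: A^{j+i}x\in\Omega\}
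\]
has at least $\delta R$ elements with probability at least $1-\e$.
This probability does not depend on $j$. There are finitely many sets
$J\subset\{0,\ldots,R-1\}$ with $|J|\ge\delta R$. By Lemma
\ref{lem:span} there are an integer $b\ge1$, common to all of them,
and integers $k_i(J)$ such that $\sum_{i\in J}k_i(J)A^i$ is $b$ times
the identity. Consequently
\begin{equation} \label{eq:combination}
b\zeta_j=\sum_{i\in J}k_i(J)\zeta_{j+i}.
\end{equation}
Choose $\eta>0$ with $R\eta\le\e$ and $\eta\sum_i|k_i(J)|<1/(2M)$ for
all these $J$.

Now take $a$ large, and approximate $f_a$ in $L^2$ by a nowhere
vanishing simple function $f$. Let $\Q$ be a finite partition which
determines $f$, $\omega_0$ and membership in $\Omega$. By
(\ref{eq:martingale}) we can make
\[
\sup_{j\ge a}\big\|e(\zeta_j)\cdot f\circ A^j-G_j\big\|_2
\quad\text{and}\quad \big\||f|-g\big\|_2
\]
as small as we please. Let $2\pi\varphi_j$ be the argument of
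$G_j/(f\circ A^j)$, with $\varphi_j=0$ where $G_j=0$. Because $g\ge
c/2$ on $\Omega$, Chebyshev's inequality shows that, for a suitable
choice of $a$ and $f$,
\begin{equation} \label{eq:prediction}
\PP\big(A^jx\in\Omega\text{ and }\|\zeta_j-\varphi_j\|>\eta\big)\le\eta
\qquad\text{for all } j\ge a.
\end{equation}

Define $\theta_j=\sum_{i\in J_j}k_i(J_j)\varphi_{j+i}$ if
$|J_j|\ge\delta R$, and $\theta_j=0$ otherwise. This variable is
measurable with respect to $\A_0\vee\Q_j^{j+R}$. Divide $\TT$ into $M$
equal arcs, one of them centered at $0$, and let $\xi_j$ be the arc
containing $b\zeta_j-\theta_j$. By (\ref{eq:combination}) and
(\ref{eq:prediction}), for $j\ge a$ this is the arc centered at $0$
with probability at least $1-\e-R\eta\ge1-2\e$. Hence
\begin{equation} \label{eq:labels}
H(\xi_j)\le h/(4K)\qquad\text{for all } j\ge a.
\end{equation}

\smallskip

\textit{Step 3: changing a block of digits}. All the choices above are
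now fixed. Let $m\ge\max(a,R)$, put $w=(K+2)m$, and let
\[
\G=\A_0\vee\Q_m^w\vee\sigma\big(\xi_j: m\le j\le(K+1)m\big).
\]
Since $N_m$ is $\A_m$-measurable and $\A_0\subset\A_m$, Lemma
\ref{lem:entropy}(i) gives
\[
I(N_m;\Q_m^w\,|\,\A_0)\le I(\Q_m^w;\A_m)=o(m).
\]
Combining this with Lemma \ref{lem:entropy}(ii) and (\ref{eq:labels}),
we get
\[
H(N_m|\G)\ge mh-o(m)-(Km+1)\frac{h}{4K}>0
\]
for all large $m$. So some atom of the countably generated
$\sigma$-algebra $\G$ contains two points $x,x'$ with different values
of $N_m$. We mark with primes the quantities attached to $x'$, and set
$N=N_m-N'_m$. Then $0<|N|\le\sqrt d\,(|A|^m+1)\le(2|A|)^m$.

Let $m\le j\le(K+1)m$. Both $\theta_j$ and $\xi_j$ are
$\G$-measurable, so $\|b\zeta_j-b\zeta'_j\|\le1/M$. On the other hand,
\[
\zeta_j-\zeta'_j=tA^{j-m}N+tA^{j-m}(y_m-y'_m).
\]
The digits $\omega_i$ and $\omega'_i$ agree for $m\le i<w$, so
$y_w-y'_w=A^{w-m}(y_m-y'_m)$. The last term above is therefore equal
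to $tA^{j-w}(y_w-y'_w)=O(\lambda^{-m})$. We conclude that, for every
large $m$,
\[
\|btA^iN\|\le2/M\qquad(0\le i\le Km).
\]
By Proposition \ref{prop:criterion}, $bt$ is rational, and so is $t$.
\qed

\bigskip

\noindent\textbf{Removing a rational leading term}.

\begin{lemma} \label{lem:dichotomy}
Let $\chi_n\in\QQ^d\setminus\{0\}$. After passing to a subsequence,
one of the following holds:
\begin{enumerate}
\item[(A)] $\|\Phi(\chi_n)\|_2\to0$.
\item[(B)] There are $\psi\in\QQ^d\setminus\{0\}$ and integers $j_n$
such that
\[
\big\|\Phi(\chi_n)-\Phi(\psi A^{j_n})\,\Phi(\chi_n-\psi
A^{j_n})\big\|_2\to0 .
\]
\end{enumerate}
\end{lemma}

\textit{Proof}. The statement is unaffected if each $\chi_n$ is
multiplied by a power of $A$. By (\ref{eq:liouville}) we have
$\chi_n^u\neq0$, so we may assume that $1\le|\chi_n^u|\le|A|$ and that
$\chi_n^u\to t\neq0$.

Applying (\ref{eq:character}) to $\chi_nA^a$ we see that, for every
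$a\ge0$,
\[
\|\Phi(\chi_n)\|_2=\|\Phi(\chi_nA^a)\|_2\le c_a(\chi_n^u)\to c_a(t).
\]
If $t$ is not rational, then (A) holds by Proposition
\ref{prop:rational}.

Otherwise $t=\psi^u$ with $\psi\in\QQ^d\setminus\{0\}$. Put
$\chi'_n=\chi_n-\psi$ and fix $a\ge0$. Apply (\ref{eq:character}) to
the frequency $\chi'_nA^a$ and the point $A^{-a}x$. Since
$(\chi'_n)^uA^a\to0$, we find $\A_{-a}$-measurable functions $u_n$ of
modulus $1$ such that $e_{\chi'_n}-u_n\to0$ uniformly. Hence
\begin{align*}
\Phi(\chi_n)-\Phi(\psi)\Phi(\chi'_n)
&=\EE\big[(e_\psi-\Phi(\psi))\,u_n\,\big|\,\T\big]+o(1)\\
&=\EE\big[(\EE[e_\psi|\A_{-a}]-\Phi(\psi))\,u_n\,\big|\,\T\big]+o(1).
\end{align*}
The upper limit of the $L^2$ norms is thus at most
$\|\EE[e_\psi|\A_{-a}]-\Phi(\psi)\|_2$. This tends to $0$ as
$a\to\infty$ by the reverse martingale theorem, and (B) follows. \qed

\medskip

Next we show that each factor split off in this way is bounded away
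from $1$ with high probability.

\begin{lemma} \label{lem:gap}
For every $\e>0$ there is $\rho\in(0,1)$ such that
$\PP(|\Phi(\chi)|>\rho)<\e$ for all $\chi\in\QQ^d\setminus\{0\}$.
\end{lemma}

\textit{Proof}. Suppose instead that $\PP(|\Phi(\chi_n)|>1-1/n)\ge\e$
for some nonzero $\chi_n$. Alternative (A) of Lemma
\ref{lem:dichotomy} is impossible. In alternative (B), the law of
$|\Phi(\psi A^{j_n})|$ does not depend on $n$, so the set
$\Omega=\{|\Phi(\psi)|=1\}\in\T$ has positive measure. Almost
everywhere on $\Omega$ we have $e_\psi=\Phi(\psi)$.

By the ergodic theorem and Lemma \ref{lem:span}, there is a finite set
$J$ such that $\{A^j:j\in J\}$ spans $\QQ[A]$ and
$\Omega'=\bigcap_{j\in J}A^{-j}\Omega\in\T$ has positive measure. The
vectors $\psi A^j$, $j\in J$, span $\QQ^d$, so the group they generate
contains $b\ZZ^d$ for some integer $b\ge1$. On $\Omega'$ every
character in this group agrees almost everywhere with a
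$\T$-measurable function, and hence so does $by_0\bmod\ZZ^d$. Thus on
$\Omega'$ the conditional law of $y_0$ given $\A_0$ has finite
support. This contradicts Lemma \ref{lem:entropy}(iii). \qed

\bigskip

\noindent\textbf{Conclusion of the proof}. Call a sequence in $\QQ^d$
\emph{escaping} if it eventually leaves every $A$-sparse set. The
terms of such a sequence are eventually nonzero. If $\chi_n$ is
escaping, then so are its subsequences, and so is $\chi_n-\psi
A^{j_n}$ for any $\psi\in\QQ^d$ and any integers $j_n$.

Suppose that $\{\chi:|\widehat\mu(\chi)|\ge\e\}$ is not sparse. Let
$F_n$ be finite sets increasing to $\QQ^d$, and choose $\chi_n$ in this
set but outside $\Sigma(F_n,n)$. Then $\chi_n$ is escaping and
$\EE|\Phi(\chi_n)|\ge\e$. Let $\rho$ be given by Lemma \ref{lem:gap}
for $\e/4$, and choose $r$ with $\rho^{r/2}<\e/2$.

Apply Lemma \ref{lem:dichotomy} to $\chi_n$, then to the remainder
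$\chi_n-\psi A^{j_n}$, and so on, $r$ times in all. Each remainder is
escaping. Alternative (A) never occurs, since it would give
$\EE|\Phi(\chi_n)|\to0$ along a subsequence. We obtain nonzero
$\psi_1,\ldots,\psi_r$ and integers $j_{n,i}$ such that, along a
subsequence,
\[
\e\le\EE|\Phi(\chi_n)|\le\EE\prod_{i=1}^r|\Phi(\psi_iA^{j_{n,i}})|+o(1).
\]
The expected number of factors exceeding $\rho$ is at most $\e r/4$.
So, outside an event of probability at most $\e/2$, at least $r/2$ of
the factors are at most $\rho$. The last expectation is therefore at
most $\e/2+\rho^{r/2}<\e$. This contradiction proves Theorem
\ref{th:sparse}. \qed

\section{Remaining proofs} \label{sec:remaining}

We use the following theorem on unit equations; see \cite{ess}. If
$\Gamma$ is a finitely generated subgroup of $\mathbb{C}^*$ and
$a_1,\ldots,a_k\in\mathbb{C}^*$, then
$a_1\gamma_1+\cdots+a_k\gamma_k=1$ has only finitely many solutions in
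$\Gamma^k$ for which no nonempty subsum of the left-hand side vanishes.
We apply it in this form:

\begin{itemize}
\item[$(*)$] Suppose that $\sum_{i=1}^ka_i\gamma_{n,i}=0$ for all
$n\in\NN$, with $a_i\in\mathbb{C}^*$ and $\gamma_{n,i}\in\Gamma$. Then
for each $i$ there is $i'\neq i$ such that
$\gamma_{n,i}/\gamma_{n,i'}$ is constant along a subsequence.
\end{itemize}
To see this, split each sum into minimal vanishing subsums, pass to a
subsequence on which the splitting is constant, and divide the subsum
containing the $i$-th term by that term.

We keep the notation $\alpha,v$ of Section \ref{sec:criterion}. Recall
that $\psi v\neq0$ for every nonzero $\psi\in\QQ^d$.

\bigskip

\textit{Proof of Theorems \ref{th:circle} and \ref{th:torus}}. Theorem
\ref{th:circle} is the case $d=1$, $A=p$, $B=q$ of Theorem
\ref{th:torus}. Since $A$ has a cyclic vector and $B$ commutes with
it, $B$ belongs to the field $\QQ[A]$. Hence $Bv=\beta v$, where
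$\beta\neq0$ and $\beta^i\neq\alpha^j$ for all $i\neq0$ and $j\in\ZZ$.

The Fourier coefficients of the law of
$(x,B^{n_1}x,\ldots,B^{n_k}x)$ are the numbers $\widehat\mu(\chi)$,
where
\[
\chi=\sum_{l=0}^k\chi_lB^{n_l},\qquad n_0=0,\quad\chi_l\in\ZZ^d .
\]
We have to show that they tend to $0$ unless
$\chi_1=\cdots=\chi_k=0$. Decreasing $k$ if necessary, assume that
$k\ge1$ and $\chi_k\neq0$. If the claim fails, then by Theorem
\ref{th:sparse} there are fixed nonzero
$\psi_1,\ldots,\psi_r\in\QQ^d$, and a sequence of tuples
$(n_1,\ldots,n_k)$ with gaps tending to infinity, along which
$\chi=\sum_i\psi_iA^{j_i}$ for some integers $j_i$. Multiplying by $v$
we get
\[
\sum_{l:\,\chi_l\neq0}(\chi_lv)\beta^{n_l}
-\sum_{i=1}^r(\psi_iv)\alpha^{j_i}=0 .
\]
By $(*)$, along a subsequence either $\beta^{n_k-n_l}$ is constant for
some $l<k$, or $\beta^{n_k}\alpha^{-j_i}$ is constant for some $i$. As
$n_k-n_l$ and $n_k$ tend to infinity, in both cases a nonzero power of
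$\beta$ is an integer power of $\alpha$. This is a contradiction. \qed

\bigskip

\textit{Proof of Theorem \ref{th:resonance}}. There are $\e>0$ and
distinct $\chi_n\in\ZZ^d$ with $|\widehat\mu(\chi_n)|\ge\e$ and
$|\widehat\nu(\chi_n)|\ge\e$. By Theorem \ref{th:sparse}, along a
subsequence,
\begin{equation} \label{eq:twosums}
\chi_n=\sum_{i=1}^r\psi_iA^{j_{n,i}}=\sum_{l=1}^{r'}\psi'_lB^{k_{n,l}}
\end{equation}
with fixed $\psi_i,\psi'_l\in\QQ^d$. Choose the subsequence and the
representation so that $r$ is minimal. Then all $\psi_i$ are nonzero.
Also, no difference $j_{n,i}-j_{n,i'}$ with $i\neq i'$ is constant
along a subsequence, since two terms could then be merged. As the
$\chi_n$ are distinct, we may assume that the integers $j_{n,1}$ are
distinct.

Multiply (\ref{eq:twosums}) by $v$, and on the right expand $v$ in a
basis of eigenvectors of $B$. This gives
\[
\sum_{i=1}^r(\psi_iv)\alpha^{j_{n,i}}
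=\sum_{l=1}^{r'}\sum_{\beta}a_{l,\beta}\,\beta^{k_{n,l}},
\]
where $\beta$ runs over the eigenvalues of $B$ and the $a_{l,\beta}$
do not depend on $n$. Discard the terms with $a_{l,\beta}=0$ and apply
$(*)$ to the term $\alpha^{j_{n,1}}$. Since $|\alpha|>1$, its ratio to
another term on the left cannot be constant along a subsequence. So
$\alpha^{j_{n,1}}\beta^{-k_{n,l}}$ is constant along a subsequence for
some $l$ and $\beta$. Comparing two values of $n$ we find
$\alpha^i=\beta^j$ with $i\neq0$, and $j\neq0$ because $|\alpha|>1$.
\qed

\bigskip

\textit{Proof of Theorem \ref{th:lagarias}}. Let $X\subsetneq\TT$ be
closed with $T_pX\subset X$. For $F\subset\NN$ consider the closed
$T_p$-invariant set
\[
X_F=\{x\in\TT: q^nx\in X\text{ for all } n\in F\}.
\]
We claim that for every $\e>0$, every infinite $\mathcal{N}\subset\NN$
has a finite subset $F$ such that $X_F$ has upper box dimension less
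than $\e$.

Suppose not, and let $F_k$ be finite sets increasing to $\mathcal{N}$.
The box dimension of a closed $T_p$-invariant set equals its
topological entropy divided by $\log p$ \cite{furstenberg}. So each
$X_{F_k}$ carries an invariant measure of entropy at least $\e\log p$.
Entropy is upper semicontinuous for $T_p$, so the same holds for
$X_{\mathcal{N}}$. Passing to an ergodic component, we get an ergodic
measure $\mu$ of positive entropy with $T_q^n\mu(X)=1$ for all
$n\in\mathcal{N}$. By Theorem \ref{th:circle} the closed set $X$ has
full Lebesgue measure, which is absurd. This proves the claim.

It follows that, for every $\e>0$, the set
\[
E(X)=\{x\in\TT: q^nx\in X\text{ for infinitely many } n\}
\]
is covered by countably many sets of upper box dimension less than
$\e$. Hence it has packing dimension zero. For each open arc with
rational endpoints, take for $X$ the set of points whose $T_p$-orbit
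avoids the arc. The union $E$ of the resulting sets $E(X)$ has the
property in the first assertion.

Now let $p=3$, $q=2$ and
$X=\{\sum_{j\ge1}d_j3^{-j}:d_j\in\{0,1\}\}$. Modulo $1$, the set
$\mathcal{E}(\RR_+)$ is contained in $E(X)$, so it has packing
dimension zero.

For finite $F\subset\NN$, let $Z_F$ be the set of $x\in\ZZ_3$ such
that $2^nx$ has no digit $2$ for all $n\in F$. If $x\in Z_F$, $n\in F$
and $j\ge1$, then
\[
2^n\,\frac{x\bmod 3^j}{3^j}\equiv\frac{2^nx\bmod 3^j}{3^j}\pmod 1,
\]
and the right-hand side lies in $X$. So the number of residues of
$Z_F$ modulo $3^j$ is at most the number of points of
$X_F\cap(3^{-j}\ZZ/\ZZ)$. Thus the upper box dimension of $Z_F$ is at
most that of $X_F$. By the claim, $\mathcal{E}(\ZZ_3)$ is covered by
countably many sets of upper box dimension less than $\e$, for every
$\e>0$. \qed

\section{Concluding remarks and open questions} \label{sec:remarks}

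\begin{enumerate}
\item \textbf{Every sparse set occurs}. Let $d=1$ and $A=p$. Given $F$
and $r$, let $b$ be a common denominator of $F$. Let $\nu$ be the law
of $\sum_{j\ge1}d_jp^{-j}$, where the $d_j$ are independent, equal to
$0$ with probability $3/4$ and to $1$ otherwise. Then $\mu=T_b\nu$ is
ergodic and has positive entropy, and
\[
|\widehat\mu(n)|=\prod_{j\ge1}\left|\tfrac34+\tfrac14e(bnp^{-j})\right|
\ge\exp\Big(-C\sum_{j\ge1}\|bnp^{-j}\|\Big).
\]
If $n\in\Sigma(F,r)\cap\ZZ$, the last sum is at most $r\max_{\psi\in
F}\sum_{j\in\ZZ}\|b\psi p^j\|$, which is finite. Together with Theorem
\ref{th:sparse} this shows that, for a sequence of integers $a_n$, we
have $T_{a_n}\mu\to\mathbf{m}$ for all ergodic $\mu$ of positive
entropy if and only if $a_n$ eventually leaves every sparse set.

\item \textbf{There is no rate of convergence}. The measure $T_q^n\mu$
gives the interval $[0,q^{-n}]$ mass at least $\mu[0,q^{-2n}]$. For a
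stationary renewal process of digits with long runs of zeros, this
mass can tend to $0$ as slowly as we wish. So the convergence in
Theorem \ref{th:circle} can be arbitrarily slow.

\item \textbf{Reducible matrices}. Theorem \ref{th:sparse} fails for
multiplication by $p$ on $\TT^2$, as the product of Lebesgue measure
and a point mass shows. Does it hold for an arbitrary ergodic
endomorphism, provided no nontrivial character agrees on a set of
positive measure with a function measurable for the Pinsker algebra?

\item \textbf{Pointwise and uniform versions}. By Theorem
\ref{th:torus} with $k=2$, for every increasing sequence $n_j$ and
every continuous $f$, the averages $\frac1N\sum_{j\le N}f(B^{n_j}x)$
converge to $\int f\,d\mathbf{m}$ in $L^2(\mu)$. We do not know
whether they converge almost everywhere. Nor do we know whether the
dimension of the sets $X_F$ in the proof of Theorem \ref{th:lagarias}
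tends to $0$ uniformly as $|F|\to\infty$. That theorem says nothing
about the particular point $1\in\ZZ_3$, which is the subject of
Erd\H{o}s' conjecture.

\item \textbf{Sums of Cantor sets}. Theorem \ref{th:resonance} shows
that the source of singularity found in \cite{nps} is absent, for all
ergodic measures of positive entropy, when neither factor is dilated.
It does not give absolute continuity, and we do not settle the
conjecture in \cite{peres-shmerkin} that non-resonant central Cantor
sets with dimensions adding up to more than $1$ have a sum of positive
measure. It would also be interesting to extend Proposition
\ref{prop:rational} to ergodic measures on central Cantor sets with
transcendental ratio, where we have no substitute for Proposition
\ref{prop:criterion}.
\end{enumerate}

\end{document}
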